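\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbf E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Q}{\mathcal Q}
\newcommand{\X}{\mathcal X}
\newcommand{\hm}{\mathcal H}
\newcommand{\bms}{\mathsf m}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}

\begin{document}
\title[Critical projections and geodesic flows]
{Projections at the critical dimension and geodesic flows on hyperbolic manifolds}
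\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact rate of decay in the Besicovitch--Federer projection theorem for regular measures whose small scale structure mixes exponentially. The family of projections need not be transversal. It follows that, in a Zariski dense convex cocompact hyperbolic manifold of any dimension $d+1$ with critical exponent $d/2$, the $\eps$-neighbourhood of the union of all bounded geodesics has volume asymptotic to an explicit multiple of $1/\log(1/\eps)$. The normalized volume on this neighbourhood converges to the projection of the measure of maximal entropy. We also obtain exact Buffon needle asymptotics for Kleinian limit sets in every dimension and codimension.
\end{abstract}

\maketitle

\section{Introduction}

An oriented hyperbolic manifold $M=\Gamma\backslash\mathbb H^{d+1}$ is \emph{convex cocompact} if $\Gamma$ acts cocompactly on the convex hull of its limit set $\Omega$. A basic example is a pair of pants with funnels attached. We always assume that $\Gamma$ is Zariski dense, which means that $\Omega$ is infinite and lies in no proper subsphere. Let $D(M)\subset T^1M$ consist of the vectors tangent to bounded complete geodesics, and let $\Pi:T^1M\to M$ be the footpoint map. Our subject is the union of these geodesics,
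\[
C(M):=\Pi(D(M)).
\]
If $\delta$ is the Hausdorff dimension of $\Omega$, then $D(M)$ has dimension $1+2\delta$. This equals $\dim M$ at the critical value $\delta=d/2$.

We denote Hausdorff and Lebesgue measures by $\hm^s$ and $\mathcal L^d$, the closed $\eps$-neighbourhood of a set $Y$ by $Y_\eps$, and the area of the unit sphere of $\R^d$ by $|S^{d-1}|$, so that $|S^0|=2$. In the upper half-space model, the Bowen--Margulis--Sullivan measure on $D(M)$ is
\[
d\bms=|\xi-\eta|^{-2\delta}\,d\hm^\delta(\xi)\,d\hm^\delta(\eta)\,ds,
\]
where $\xi,\eta\in\Omega$ are the endpoints of a geodesic and $s$ is arc length. Given $v\in D(M)$, choose the model so that $v$ lifts to the downward vector at $(0,1)$. Let $\Theta$ be the mean of $\hm^\delta(\Omega\cap B(0,1))$ when $v$ has law $\bms/\|\bms\|$. This is the average density of $\Omega$, cf.\ \cite{BF}.

\begin{theorem}\label{geod}
If $\delta=d/2$, then for every continuous function $f$ on $M$,
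\[
\lim_{\eps\to0}\ \log(1/\eps)\int_{C(M)_\eps}f\,d\vol
=\frac{|S^{d-1}|}{\delta^2\Theta^2}\int f\circ\Pi\,d\bms .
\]
\end{theorem}

For pairs of pants, Hovila, J\"arvenp\"a\"a, J\"arvenp\"a\"a and Ledrappier \cite{HJJL} proved that $C(M)$ has positive area precisely when $\delta>1/2$. Away from $\delta=1/2$ this rests on the work of Ledrappier and Lindenstrauss \cite{LL}. At $\delta=1/2$ they used a Besicovitch--Federer theorem for transversal families, which gives no rate. For $d\ge2$ transversality is lost \cite{JJL}; dimension bounds on general manifolds can be found in \cite{Li}. Theorem \ref{geod} gives the rate and the constant in all dimensions. It also identifies $\Pi_*\bms$, up to a constant, as the Minkowski content of $C(M)$.

We deduce Theorem \ref{geod} from a projection theorem. Its terms, and the positive function $\kappa$, are explained in Definitions \ref{equi}--\ref{family}. Transversality is required only of the symmetries of the tangent measures. The family itself may have a single parameter, whatever the dimension of the target.

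\begin{theorem}\label{main}
Let $m$ be a $d$-regular measure on $\R^n$ which is equidistributed for a scenery, and let $\{P_t:\mathcal U\to\R^d\}_{t\in\mathcal T}$ be an admissible family. Let $U\subset\mathcal U$ be compact with $m(\partial U)=0$, put $E=U\cap\spt m$, and let $\nu_t$ be the image of $1_U\,\kappa(DP_t)^{-1}m$ under $P_t$. Then, as $\eps\to0$,
\begin{enumerate}
\item $\mathcal L^d((P_tE)_\eps)=O(1/\log(1/\eps))$ for every $t$, locally uniformly in $t$;
\item for every $f\in C_c(\mathcal T\times\R^d)$,
\[
\log(1/\eps)\int_{\mathcal T}\int_{(P_tE)_\eps}f(t,x)\,dx\,dt\longrightarrow
2\int_{\mathcal T}\int f(t,x)\,d\nu_t(x)\,dt .
\]
\end{enumerate}
\end{theorem}

For orthogonal projections, the question of the rate is Buffon's needle problem. Mattila \cite{Ma} proved a lower bound of order $1/\log(1/\eps)$ for the average projection. Peres and Solomyak \cite{PS} showed that random Cantor sets attain this order, and Chang, Shmerkin and Suomala \cite{CSS} obtained almost sure asymptotics for random grid constructions. For the four-corner Cantor set, the power law of \cite{NPV} was recently improved by Marshall and Uriarte-Tuero \cite{MU} to the order $1/\log(1/\eps)$ up to a power of $\log\log(1/\eps)$, and some such loss is necessary \cite{BV}. For each $\alpha<1$, a self-similar set satisfying the bound $O(\log^{-\alpha}(1/\eps))$ in every direction is constructed in \cite{JMMR}. Our mixing hypothesis excludes these self-similar sets, but it holds for Kleinian limit sets (Corollary \ref{buffon}).

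The smoothed densities of a projected measure form a martingale. We show that its conditional variance is proportional to its value and that its jumps are small. It therefore behaves like a critical branching process, and Theorem \ref{main} is the counterpart of the theorems of Kolmogorov and Yaglom \cite{AN}. Branching arguments are used for random sets in \cite{PS}; here there is no independence to start from. The study of projections through tangent measures goes back to Furstenberg and to Hochman and Shmerkin \cite{HS}.

Section \ref{proj} contains the proof of Theorem \ref{main}. In Section \ref{dyn} we derive its hypotheses from the exponential mixing of the frame flow and prove Theorem \ref{geod}.

\section{Projections}\label{proj}

Fix $C_0\ge1$ and $0<\alpha\le1$. A non-zero Radon measure $\om$ on $\R^n$ is \emph{$s$-regular} if $C_0^{-1}r^s\le\om(B(z,r))\le C_0r^s$ for all $z\in\spt\om$ and $r>0$. For such $z$ and $r$ put $\om_{z,r}(Y)=r^{-s}\om(z+rY)$. Let $\mathcal R$ be the set of $s$-regular measures with $0\in\spt\om$, with the bounded pseudometric
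\[
\sup\Big\{\int g\,d(\om-\om')\ \Big|\ \Lip g\le1,\ \spt g\subset B(0,1)\Big\}.
\]
The image of $\om$ under a map $P$ is written $P\om$.

\begin{definition}\label{equi}
Let $\PP$ be a probability measure on $\mathcal R$, with expectation $\EE$. An $s$-regular measure $\om$ is \emph{equidistributed} if
\begin{equation}\label{E}
\Big|\int g(z)\big(F(\om_{z,r})-\EE F\big)\,d\om(z)\Big|\le C_0\Lip(F)\,(r/\varrho)^\alpha\varrho^s
\end{equation}
whenever $0<r\le\varrho$, $F$ is a Lipschitz function on $\mathcal R$, and $g$ is $\varrho^{-1}$-Lipschitz and supported in a ball of radius $\varrho$.
\end{definition}

\begin{definition}\label{scen}
A \emph{scenery} consists of such a $\PP$ and a Lie group $H\subset GL(n,\R)$ containing the positive scalars, with two properties. First, $\PP$-almost every $\om$ is equidistributed. Second, $\PP$ is invariant under $\om\mapsto\mathsf c(h)\,h\om$ for all $h\in H$, where $\mathsf c:H\to(0,\infty)$ is a smooth homomorphism with $\mathsf c(r\,\mathrm{Id})=r^s$.
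\end{definition}

For the rest of this section we fix a scenery with $s=d$, an integer. Let $\mathfrak h\cong\R^l$ be the Lie algebra of $H$, and write $h_\la=\exp\la$. Consider a linear map $Q:\R^n\to\R^d$ such that
\begin{equation}\label{sub}
Q(\mathfrak hy)=\R^d\quad\text{for all }y\ne0 .
\end{equation}
Then $\la\mapsto Qh_\la y$ is a submersion near $0$. The measure $\bar\om=\EE\,\om$ is unchanged by smooth averaging over $\la$. Hence, for $g\in C_c^\infty(\R^n\setminus\{0\})$, the measure $Q(g\bar\om)$ has a smooth density, which depends smoothly on $Q$. Fix a smooth radial $\vartheta$ with $1_{B(0,1/2)}\le\vartheta\le1_{B(0,1)}$. We define $\kappa(Q)$ as the value at $0$ of this density for $g=\vartheta(\cdot/e)-\vartheta$.

\begin{definition}\label{family}
A linear map $Q$ is \emph{admissible} if \eqref{sub} holds and $\kappa(Q)>0$. Let $\mathcal U\subset\R^n$ be open and let $\mathcal T$ be open in a Euclidean space. A family $P_t(z)$, smooth on $\mathcal T\times\mathcal U$, is \emph{admissible} if all derivatives $DP_t(z)$ with respect to $z$ are admissible and, for $t,z,z'$ in any given compact sets,
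\begin{equation}\label{sep}
|P_tz-P_tz'|+|\partial_t(P_tz-P_tz')|\ge c|z-z'|\quad\text{with some }c>0 .
\end{equation}
\end{definition}

Fix a compact set $\Q$ of admissible linear maps. All estimates are uniform in $Q\in\Q$. The positive constants $C,c$ may change from line to line, and $A$ denotes a large integer which may change from lemma to lemma.

Let $\Lambda\subset\mathfrak h$ be a small cube centred at $0$. For each unit vector $y$, the map $\la\mapsto Qh_\la y$ is uniformly bi-Lipschitz on $\Lambda$ in a suitable set of $d$ coordinates. Thus, for every cube $J\subset\Lambda$ of side $\eta$, every $y\neq0$ and every $G\ge0$,
\begin{equation}\label{T}
\int_JG(Qh_\la y)\,d\la\le C\eta^{l-d}|y|^{-d}\int G .
\end{equation}
For a measure $\om$, a map $P$ and a compact set $U'$, put
\[
\rho_w(x)=w^{-d}\om\{z\in U'\mid |Pz-x|\le w\}.
\]
When $P=Q$ we take $U'=B(0,4)$. The invariance of $\PP$ and \eqref{T} give, for $w\le1$,
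\begin{equation}\label{energy}
\EE\|\rho_w\|_2^2\le C\,\EE\iint_{B(0,8)^2}\min(w^{-d},|z-z'|^{-d})\,d\om\,d\om\le C\log(2/w).
\end{equation}

For a kernel $g$ on $\R^d$ write $g_w=w^{-d}g(\cdot/w)$ and $\check g(x)=g(-x)$. Fix a smooth even probability density $\varphi$ which is positive exactly on the open ball of radius $1/2$. Set
\[
k=\varphi*\varphi_{e^{-1}}*\varphi_{e^{-2}}*\cdots,\qquad k^j=k_{e^{-j}},\qquad
\psi^u=k^1(\cdot+u)-k\quad(|u|\le\tfrac12).
\]
These kernels are smooth and supported in $B(0,1)$, with $k(0)>0$ and $\int\psi^u=0$. Moreover,
\[
\Psi:=\int\varphi(u)\,\psi^u*\check\psi^u\,du=(k*k)_{1/e}-k*k .
\]
We write $\psi$ for any $\psi^u$; the estimates are uniform in $u$. For fixed $g\in C_c^\infty(\R^n)$ and $w\le1$,
\begin{gather}
\int(\psi*\check\psi)_w(Qy)g(y)\,d\bar\om=O(1),\qquad
\int e^{i\xi\cdot Qy}g(y)\,d\bar\om=O(|\xi|^{-d}),\label{mean1}\\
\int\Psi_w(Qy)\vartheta(y)\,d\bar\om=\kappa(Q)+O(w).\label{mean2}
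\end{gather}
Indeed, $\bar\om$ is homogeneous of degree $d$. If we cut $g\bar\om$ smoothly into shells $|y|\asymp e^{-i}$, these project to densities $p_i(e^ix)$ with $(p_i)$ bounded in $C_c^\infty$. Summing over the shells outside $B(0,w)$, respectively $B(0,1/|\xi|)$, and estimating the rest by its mass, we get \eqref{mean1}. By homogeneity the integral in \eqref{mean2} equals $\int(k*k)_w(Qy)(\vartheta(y/e)-\vartheta(y))\,d\bar\om$, which proves \eqref{mean2}.

We decompose measures using a smooth even probability density $\beta$ supported in $B(0,1/4)\subset\R^n$. For $r\ge w$, the \emph{pieces of size $r$} and their fluctuations are
\[
\om^y=\beta((\cdot-y)/r)\,\om,\qquad f^y=\psi_w*P\om^y .
\]
Let $d_ry$ be $r^{-n}\mathcal L^n$ restricted to $(\spt\om)_{r/4}$. Then $\om=\int\om^y\,d_ry$, and a ball of radius $\varrho\ge r$ has $d_ry$-measure at most $C(\varrho/r)^d$. For Lipschitz $\chi$, as long as the pieces involved lie in $U'$,
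\begin{equation}\label{pieces}
\psi_w*P(\chi\om)=\int\chi(y)f^y\,d_ry+O(r\Lip(\chi)\rho_w),\qquad\int|f^y|\,d_ry\le C\rho_w .
\end{equation}

In the next three lemmas $P=Q$ and $R\ge2$. The passage from equidistribution to Fourier decay in the first of them is a known device; see for instance \cite{ARW}.

\begin{lemma}\label{single}
Let $\om$ be equidistributed and $r=Rw$. Then $\int_B\|f^y\|_2^2\,d_ry\le C\varrho^d$ for every ball $B$ of radius $\varrho\ge R^Ar$, and $\|\widehat{f^y}\|_\infty\le CR^{-c}r^d$ for every $y$.
\end{lemma}

\begin{proof}
Take a $\varrho^{-1}$-Lipschitz $g$ with $1_B\le g\le1_{2B}$. Expanding the square gives
\[
\int g(y)\|f^y\|_2^2\,d_ry=\int g(z)F(\om_{z,r})\,d\om(z)+O(R^dr\varrho^{d-1}),
\]
where $F(\om)=\int(\psi*\check\psi)_{1/R}(Qy)\,(\beta*\beta)(y)\,d\om(y)$. Since $\Lip F\le CR^{d+1}$, the first claim follows from \eqref{E} and \eqref{mean1}.

For the second, rescale so that $r=1$. Let $|\xi|\ge1$ and $r_1=|\xi|^{a-1}$, with $a>0$ small. Decompose $\om^y$ into pieces of size $r_1$ and use the Cauchy--Schwarz inequality:
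\[
|\widehat{Q\om^y}(\xi)|^2\le C\Big|\int\beta(z-y)^2F(\om_{z,r_1})\,d\om(z)\Big|+Cr_1,
\]
where now $F(\om)=\int e^{ir_1\xi\cdot Qy}(\beta*\beta)(y)\,d\om(y)$. By \eqref{E} and \eqref{mean1} this is at most $C(|\xi|^{-ad}+|\xi|^ar_1^\alpha)\le C|\xi|^{-c}$. It remains to note that $|\hat\psi(\xi/R)|\le C\min(1,|\xi|/R)$.
\end{proof}

The symmetries of the scenery move distant pieces past each other, and this decorrelates them.

\begin{lemma}\label{far}
Let $r=Rw\le1$ and $\mathcal D=\{(y,y')\in B(0,1)^2\mid|y-y'|\ge R^Ar\}$. For all $p\in\R^d$ and $v\ge C$,
\begin{align}
\EE\iint_{\mathcal D}|\langle f^y,f^{y'}(\cdot+p)\rangle|\,d_ry\,d_ry'&\le CR^{-c}\log(2/w),\label{far1}\\
\EE\iint_{\mathcal D}\big\langle(|f^y|-v)_+,(|f^{y'}|-v)_+\big\rangle\,d_ry\,d_ry'&\le Cv^{-2}\log(2/w).\label{far2}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{far2} put $p=0$. Replace $\om$ by $\om_\la=\mathsf c(h_\la)h_\la\om$, substitute $h_\la y,h_\la y'$ for $y,y'$, and average over $\la\in\Lambda$. The fluctuation at $h_\la y$ is the translate by $Qh_\la y$ of
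\[
F_\la^y(x)=\mathsf c(h_\la)\int\psi_w(x-Qh_\la(z-y))\,\beta(h_\la(z-y)/r)\,d\om(z).
\]
This function is supported in $B(0,Cr)$, and $|F^y_\la|\le CR^d$, $|\partial_\la F^y_\la|\le CR^{d+1}$. Divide $\Lambda$ into cubes $J$ of side $\eta\asymp R^{-2d-2}$, and let $F^y_J$ be the value at the centre of $J$. On $J$, the two integrands are at most $G(Qh_\la(y-y')+p)$, where, respectively,
\begin{align*}
G(x)&=|\langle F_J^y,F_J^{y'}(\cdot+x)\rangle|+CR^{-1}r^d1_{B(0,Cr)}(x),\\
G(x)&=\big\langle(|F_J^y|-v/2)_+,(|F_J^{y'}(\cdot+x)|-v/2)_+\big\rangle .
\end{align*}
Almost surely Lemma \ref{single} applies to $\om_\la$ at all the centres. In the first case, the Cauchy--Schwarz inequality and Plancherel's theorem give $\int G\le CR^{-c}r^d(r^d+\|F_J^{y'}\|_2^2)$. In the second, $\int G\le v^{-2}\|F_J^y\|_2^2\|F_J^{y'}\|_2^2$.

Let $\varrho$ be the smallest radius allowed in Lemma \ref{single}. Cover the relevant $y$ by balls of radius $\varrho$, centred on $\spt\om$ and with bounded overlap. For two such balls $B,B'$, the integral of $\int G$ over $(y,y')\in B\times B'$ is at most $Cb\varrho^{2d}$, where $b=R^{-c}$ or $b=v^{-2}$. If $A$ is large, only pairs of balls whose centres $z,z'$ are at distance $\sigma\ge4\varrho/\eta$ occur. A cube $J$ contributes for this pair only if $|Qh_\la(z-z')+p|\le C\eta\sigma$ throughout $J$. By \eqref{T} there are at most $C\eta^{d-l}$ such cubes, and each contributes at most $C\eta^{l-d}\sigma^{-d}b\varrho^{2d}$. Finally, $\sum_{B\ne B'}\varrho^{2d}\sigma^{-d}\le C\log(2/w)$ by regularity.
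\end{proof}

The next lemma is our substitute for the transversality of $P_t$. It says that motion along a single line is enough to decorrelate a piece from any bounded function.

\begin{lemma}\label{line}
Let $\om$ be equidistributed and $r=R^Aw$. For every $y$, every $p\in\R^d$ with $|p|\ge Rw$, and every function $g$ with $|g|\le1$,
\[
\int_0^1|\langle f^y(\cdot+hp),g\rangle|\,dh\le CR^{-c}r^d .
\]
\end{lemma}

\begin{proof}
We may assume that $R$ is large and, by subdividing and rescaling, that $|p|=Rw=1$. Let $f_1^x$ be the fluctuations of the pieces of size $1$, and put
\[
a(x)=\int_{-1}^1|\langle f_1^x,f_1^x(\cdot+hp)\rangle|\,dh,\qquad F(\om)=\int_{|x|\le1/2}a(x)\,dx .
\]
For any choice of signs, $\int_0^1\pm f_1^x(\cdot+hp)\,dh$ is supported in a ball of radius $C$ and has squared $L^2$ norm at most $a(x)$. Therefore $\int_0^1|\langle f_1^x(\cdot+hp),g\rangle|\,dh\le Ca(x)^{1/2}$. By \eqref{pieces}, the Cauchy--Schwarz inequality and regularity, the integral in the lemma is at most
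\[
Cr^{d-1}+Cr^{d/2}\Big(\int_{B(y,r)}F(\om_{z,1})\,d\om(z)\Big)^{1/2}.
\]
Since $\Lip F\le R^C$, by \eqref{E} it suffices to show that $\EE F\le CR^{-c}$.

The range $|h|\le R^{-1/2}$ contributes $O(R^{-1/2}\log R)$ by \eqref{energy}. For larger $|h|$, use \eqref{pieces} to decompose $f_1^x$ into pieces of size $r_1=R^bw$, with $b>0$ small. The expected error in the inner product is $O(r_1\log R)$. Only pieces at distance at least $cR^{-1/2}$ from each other interact, so \eqref{far1} applies with $R^b$ in place of $R$.
\end{proof}

We now introduce the martingale. Let $X_0$ be distributed according to $\mathcal L^d$, and let $X_{j+1}=X_j+e^{-j}u_j$, where the $u_j$ are independent with density $\varphi$. Denote the resulting $\sigma$-finite integral by $\E$ and the filtration by $(\F_j)$. Each $X_j$ is distributed according to $\mathcal L^d$. Given $\om$, $P$ and a weight $\chi\ge0$, the sequences
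\[
Z_j=k^j*P(\chi\om)(X_j),\qquad Z'_j=k^j*P(\kappa(DP)\chi^2\om)(X_j)
\]
are non-negative martingales. Given $j$ and an integer lag $L\le j$, we write
\[
w=e^{-j},\qquad W=e^{L-j},\qquad\Delta_j=Z_{j+1}-Z_j=\psi_w^{u_j}*P(\chi\om)(X_j),
\]
and $V_j=\E[\Delta_j^2\mid\F_{j-L}]$.

In the following lemma $P$ is a $C^2$ map near $U'$ with derivatives in $\Q$, and $\chi$ is Lipschitz and supported in the interior of $U'$. The constants depend only on bounds for these data.

\begin{lemma}\label{local}
There is $a>0$ with the following property. Let $\om$ be equidistributed, let $L$ be large and $j\ge2L$, and suppose that $R\ge2$, $Rw\le r\le D/R$ and $D\le e^{aL}w$. Then for every Borel set $\G\subset\R^d$,
\[
\E\,1_\G(X_{j-L})|V_j-Z'_{j-L}|\le\frac CR\Big(1+\int_{\G_{3W}}\rho_w^2\Big)
+C\iint|\langle f^y,f^{y'}\rangle|\,d_ry\,d_ry'.
\]
The last integral is over $y,y'\in\spt\chi$ with $|y-y'|\ge D$ and $Py\in\G_W$, and is averaged over $u$ with density $\varphi$.
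\end{lemma}

\begin{proof}
The density $\tilde k$ of $X_j-X_{j-L}$ is supported in $B(0,W)$ and satisfies $|\nabla\tilde k|\le CW^{-d-1}$ and $\|\tilde k-k^{j-L}\|_1\le Cw/W$. On $\{X_{j-L}=x\}$,
\[
V_j=\iint\varphi(u)\,\tilde k(x'-x)\,\big(\psi^u_w*P(\chi\om)(x')\big)^2dx'\,du .
\]
Expand the square as an integral over $z,z'$, and replace $\tilde k(x'-x)$ by $\tilde k(Pz-x)$. The error in $L^1(\G)$ is at most $C(w/W)\int_{\G_{3W}}\rho_w^2$, and we are left with
\[
\iint\tilde k(Pz-x)\chi(z)\chi(z')\Psi_w(Pz-Pz')\,d\om(z)\,d\om(z').
\]
Split this into a near and a far part with the factor $\vartheta((z-z')/4D)$.

In the far part, decompose both measures into pieces of size $r$, and replace the factor multiplying $\Psi_w$ by its value at $(y,y')$. The error in $L^1(\G)$ is at most $C(r/D)\int_{\G_{3W}}\rho_w^2$. What remains is bounded by the last term of the lemma.

In the near part, use a $C/W$-Lipschitz partition of unity in $z$, subordinate to balls of radius $W$. On the ball with centre $z_0$, replace $\chi(z')$ by $\chi(z)$ and $Pz-Pz'$ by $Q(z-z')$, where $Q=DP(z_0)$. The integral in $z'$ becomes
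\[
\chi(z)F(\om_{z,4D})+O(W(D/w)^{d+1}),\qquad F(\om)=\int\Psi_{w/4D}(Qy)\vartheta(y)\,d\om(y).
\]
By \eqref{E} and \eqref{mean2} we may replace $F$ by $\kappa(DP(z))$. After integrating in $x$ and summing over the balls, the total error is
\[
O\big((D/w)^{d+1}(W+(D/W)^\alpha)+w/D\big).
\]
This is $O(1/R)$ if $a$ is small. Replacing $\tilde k$ by $k^{j-L}$ leaves $Z'_{j-L}$.
\end{proof}

We return to $P=Q$ and a random $\om$. Let $\X$ be the set of non-negative $1$-Lipschitz functions supported in $B(0,1)$. Its largest element is $\chi_*=(1-|z|)_+$.

\begin{lemma}\label{model}
For $j\ge2L\ge2$,
\begin{equation}\label{var}
\EE\sup_{\chi\in\X}\E|V_j-Z'_{j-L}|\le Cje^{-cL}.
\end{equation}
Moreover, there is $0<\gamma<1$ such that $\EE\,\E Z_N^{2+\gamma}\le CN^3$ for $\chi=\chi_*$ and all $N\ge1$.
\end{lemma}

\begin{proof}
For bounded $L$, \eqref{var} follows from \eqref{energy}. Otherwise combine Lemma \ref{local}, \eqref{energy} and \eqref{far1}, taking $\G=\R^d$, $r=Rw$ and $D=R^Ar=e^{aL}w$.

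For the second claim, fix any $L\ge1$. Let $\tau$ be the first $j\ge L$ with $\rho_{2e^{-j}}(X_j)>e^L$, and put $\bar\tau=\min(\tau+L,N)$. Since $Z_i\le Ce^{d(i-j)}\rho_{2e^{-j}}(X_j)$ for $i\ge j$, we have $Z_{\bar\tau}\le Ce^{(2d+1)L}$. For $j\le N$, \eqref{energy} gives
\[
\EE\,\E1_{\tau\le j}Z_j=\EE\,\E1_{\tau\le j}Z_\tau\le Ce^{-L}\sum_{1\le i\le N}\EE\|\rho_{2e^{-i}}\|_2^2\le CN^2e^{-L}.
\]
Hence, by \eqref{var} and $Z'\le CZ$,
\[
\EE\,\E(Z_N-Z_{\bar\tau})^2=\sum_{2L\le j<N}\EE\,\E1_{\tau\le j-L}V_j\le CN^3e^{-cL}.
\]
As $L$ is arbitrary, $\EE\,\E(Z_N-S)_+^2\le CN^3S^{-c}$ for all large $S$. Together with $\E Z_N\le C$ this proves the claim.
\end{proof}

Let $q(N)$ be the supremum of $\mathcal L^d\big((Q(B\cap\spt\om))_{e^{-N}}\big)$ over all equidistributed $\om$, unit balls $B$ and $Q\in\Q$. It is bounded and non-increasing. The next two lemmas feed each other: small projections force the jumps of $Z$ to be small, and small jumps force small projections.

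Put $\zeta(x)=\min(1,(2-x)_+)$. For $1\le K\le\infty$ and $S\ge0$ define
\[
T_j(S)=\sup_{\chi\in\X}\E\big[\zeta(Z_{j-L}/K)\,(|\Delta_j|-S)_+^2\big].
\]
As a function of $(\om,Q)$ it has Lipschitz constant at most $e^{Cj}$.

\begin{lemma}\label{jumps}
Suppose that $q(N)=O(N^{-\theta})$, where $0\le\theta\le1$, and let $\eps>0$. There is $c>0$ such that, for large $N$, $L=\lceil\log^2N\rceil$, $L\le j\le N$ and all $K$,
\[
\EE\,T_j\big(\min(K,N)^{1-\theta}N^{1/2+\eps}\big)\le N^{-c}.
\]
\end{lemma}

\begin{proof}
Fix $0<b<\min(\eps/5,\gamma/14)$. Put $v=N^{1/2+b}$ and $n_0=\min(K,N)^{1-\theta}N^{3b}$. If $j\le N^{2b}$, Lemma \ref{model} gives $\EE T_j(v)\le Cj^3v^{-\gamma}\le CN^{-b}$. For larger $j$, let $j_1=\lceil jN^{-b}\rceil$ and $j_2=(A+1)j_1+2$, with $A$ from Lemma \ref{far}. We claim that
\begin{equation}\label{step}
\EE\,T_j(C_1S+vn_0)\le C\,\EE\,T_{j_2}(S)+CN^{-b},
\end{equation}
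where $C_1=1+\Lip\vartheta$. Since $N^b\le j_2\le jN^{-b/2}$, at most $2/b$ applications of \eqref{step} then prove the lemma.

Use pieces of size $r=Rw$, where $R=e^{j_1}$, and put $D=e^{j_2}w\ge4R^Ar$. Let $\mathcal N$ be the $d_ry$-measure of the set of $y\in B(0,1)$ such that $X_{j-L}\in(Q\spt\om^y)_{2W}$. Only these $y$ can have $f^y(X_j)\ne0$, and
\[
\E\mathcal N\le Cq(j_1-L)\le Cj^{-\theta}N^b .
\]
Now use \eqref{var}, \eqref{energy} and the inequalities $x\zeta(x/K)\le2K$ and $x\le jN^b+x^2/(jN^b)$. They show that the event $\{\mathcal N>n_0\}\in\F_{j-L}$ contributes to the left side of \eqref{step} at most
\[
C\min(K,jN^b)\,j^{-\theta}N^b/n_0+CN^{-b}\le CN^{-b}.
\]

Suppose that $\mathcal N\le n_0$. With $u=u_j$, consider the measure $\pi=(|f^y(X_j)|-v)_+\,d_ry$ on $B(0,1)$, and let $Y=(\pi\times\pi)(\mathcal D)$. If $\pi\ne0$, we can choose $y_0\in\spt\pi$ so that the $\pi$-mass outside $B(y_0,D/4)$ is at most $\min(\|\pi\|,Y/\|\pi\|)\le Y^{1/2}$. If $\pi=0$, take $y_0=0$. Let $\Delta_j^z$ be the increment for the weight $\chi\vartheta((\cdot-z)/D)$. For every $z\in B(y_0,D/4)$, \eqref{pieces} gives
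\[
|\Delta_j-\Delta_j^z|\le vn_0+Y^{1/2}+CR^{-1}\rho_w(X_j).
\]
Averaging over these $z$, we obtain
\begin{multline*}
(|\Delta_j|-C_1S-vn_0)_+^2\\
\le CD^{-d}\int_{B(0,2)}(|\Delta^z_j|-C_1S)_+^2\,d\om(z)+CY+CR^{-2}\rho_w(X_j)^2 .
\end{multline*}
By \eqref{far2} and \eqref{energy}, the last two terms contribute $O(N^{-b})$. Decreasing the weight increases $\zeta(Z_{j-L}/K)$. Hence, after rescaling, the first term contributes at most $C\,\EE\int_{B(0,2)}T_{j_2}(S)(\om_{z,D})\,d\om(z)$. By \eqref{E} this is at most $C\,\EE T_{j_2}(S)+Ce^{Cj_2}D^\alpha$, which proves \eqref{step}.
\end{proof}

We will use the following covering estimate twice. Let $P$ be as in Lemma \ref{local}, let $\chi\ge c$ on a neighbourhood of a compact set $E'\subset\spt\om$, and let $Y=(PE')_{e^{-N-2\ell}}$, where $N$ is large. Then
\begin{equation}\label{cover}
\int\big(k^N*1_Y-Cq(\ell)\,k^N*P(\chi\om)\big)_+\le Ce^{-\ell}.
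\end{equation}
Indeed, cover $E'$ with bounded overlap by balls $B$ of radius $r=e^{-N-\ell}$ centred on $E'$. The part of $Y$ coming from $B$ lies within $Cr$ of every point of $PB$. By linearizing $P$ we see that its measure is at most $Cq(\ell)\om(B)$. Replacing it by the corresponding multiple of $P(\om|_B)$ changes the convolution by $O(e^{-\ell}\om(B))$ in $L^1$.

\begin{lemma}\label{decay}
We have $q(N)=O(1/N)$.
\end{lemma}

\begin{proof}
Assume that $q(N)=O(N^{-\theta})$. Let $K\le N$, $S=K^{1-\theta}N^{0.51}$, $L=\lceil\log^2N\rceil$ and $\chi=\chi_*$. Let $\tau$ be the first $j$ with $Z_j>K$, and put $\bar\tau=\min(\tau+L,N)$. Then
\[
Z_{\bar\tau}\le K+(L+1)S+Z_L+\sum_{\max(\tau-1,L)\le j<\bar\tau}(|\Delta_j|-S)_+ .
\]
The sum has at most $L+1$ terms, and $Z_{j-L}\le K$ in each. For non-negative numbers, $x\le a+b$ implies $x^2\le2ax+b^2$. So \eqref{energy} and Lemma \ref{jumps} give $\EE\,\E Z_{\bar\tau}^2\le C(K+LS+LN^{1-c})$. On the other hand, by \eqref{var},
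\[
\EE\,\E Z_{\bar\tau}^2\ge\sum_{2L\le j<N}\EE\,\E1_{\tau>j-L}V_j\ge(N-2L)\,\EE\,\E1_{\tau>N}Z'_N-o(1).
\]
If $LS=o(N)$, it follows that $\EE\,\E1_{\tau>N}Z'_N\le CK/N+o(1)$.

Let $Y=(Q(B(0,1/2)\cap\spt\om))_{e^{-3N}}$. We have $\mathcal L^d(Y)=\E\,k^N*1_Y(X_N)$, and $\E1_{\tau\le N}\le C/K$ by Doob's inequality. Using \eqref{cover} on $\{\tau>N\}$, we get
\[
\EE\,\mathcal L^d(Y)\le C/K+(CK/N+o(1))\,q(N).
\]
The function $F(\om)=\int\min\big(1,k^{3N}*Q((\frac12-|z|)_+\om)\big)\,dx$ has Lipschitz constant at most $e^{CN}$. It lies between $c\mathcal L^d\big((Q(B(0,1/4)\cap\spt\om))_{ce^{-3N}}\big)$ and $\mathcal L^d(Y)$. Given any equidistributed measure, cover its support in a unit ball by balls of radius $r/8$, where $r=e^{-C'N}$ and $C'$ is large, and apply \eqref{E} to $F$. This yields
\[
q(AN)\le C/K+(CK/N+o(1))\,q(N),
\]
with $A$ and $C$ independent of $K$.

Take $K=\eta N^{\theta'}$ with $\theta'\le1$ and $C\eta<1/(4A)$. Iterating along the powers of $A$ gives $q(N)=O(N^{-\theta'})$. The condition $LS=o(N)$ holds if $\theta'(1-\theta)\le0.48$. We can therefore pass from $\theta=0$ to $0.4$, then to $0.8$, and then to $1$.
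\end{proof}

We now turn to the measure $m$ and the family $P_t$ of Theorem \ref{main}. Fix a closed cube $I\subset\mathcal T$ and a compact neighbourhood $U'\subset\mathcal U$ of $U$. Let $\Q$ contain the derivatives $DP_t(z)$ for $t\in I$ and $z$ near $U'$. Fix a Lipschitz function $0\le\chi_0\le1$ supported in the interior of $U'$, and use the weight $\chi=\chi_0/\kappa(DP_t)$. From now on $\E$ includes integration over $t\in I$, and $t$ is $\F_0$-measurable. The weight is chosen so that
\begin{equation}\label{rate}
\E|Z_j-Z_j'|\le C\int\chi_0(1-\chi_0)\,dm,
\end{equation}
with $C$ independent of $\chi_0$.

Estimates for $\PP$ pass to small pieces of $m$ as follows. Linearizing $P_t$ on a ball of radius $r$ changes the projection of that ball, smoothed at scale $r/R$, by $O(rR^{d+1})$ pointwise. If $F_Q\ge0$ is Lipschitz in $(\om,Q)$, then \eqref{E} with $\varrho=\sqrt r$ gives
\begin{equation}\label{transfer}
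\int_{U'}F_{DP_t(z)}(m_{z,r})\,dm(z)\le C\sup_{Q\in\Q}\EE F_Q+C\Lip(F)\,r^{\alpha/2}.
\end{equation}

\begin{lemma}\label{famvar}
For large $L$ and $j\ge AL$ there is an event $G\in\F_{j-L}$ such that
\[
\E1_{G^c}\le Ce^{-cL}\quad\text{and}\quad\E1_G|V_j-Z'_{j-L}|\le Cje^{-cL}.
\]
\end{lemma}

\begin{proof}
Let $A_1$ be the exponent of Lemma \ref{line}, and let $A_2$ be much larger. Define $R$, $r$ and $D$ by $r=R^{A_1}w$ and $D=R^{A_2}w=e^{aL}w$. The numbers $K$ and $K_1$ below will be small powers of $R$.

Cover $U'\cap\spt m$ with bounded overlap by balls of radius $W$. Let $\G^t$ be the set of $x$ that are within $4W$ of the $P_t$-images of at most $K$ of these balls, and let $G=\{X_{j-L}\in\G^t\}$. Then $\E1_{G^c}\le C/K$. On $\G^t_{3W}$ at most $K$ balls contribute to $\rho_{w'}$ if $w\le w'\le W$. So H\"older's inequality, Lemma \ref{model} and \eqref{transfer} give
\begin{equation}\label{mom}
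\int_{\G^t_{3W}}(\rho_{w'}^2+\rho_{w'}^{2+\gamma})\le CK^2L^3\le CK^3 .
\end{equation}
It remains to bound the integral over $t$ of the last term in Lemma \ref{local}.

Call $(t,y)$ \emph{heavy} if $\rho_{C_2r}(P_ty)>K_1$, where $C_2$ is a large constant. By \eqref{mom}, the heavy pieces occurring in that term have total mass at most $CK^3/K_1$. Using \eqref{pieces} and splitting according to whether $\rho_w>K_1^{1/2}$, we see that they contribute $O(K^3K_1^{-\gamma/2})$. With the same error we may truncate $f^{y'}$ at the heights $\pm K_1$.

Consider the pairs with $\sigma\le|y-y'|<2\sigma$, where $\sigma\ge D$. Divide $I$ into cubes $J$ of side comparable to $C_3Rw/\sigma$, with $C_3$ large. Fix $y$ and a cube $J$ containing a time $t_0$ such that $(t_0,y)$ is not heavy. If $y'$ contributes on $J$, then $|P_{t_0}y-P_{t_0}y'|\le Cr$. These $y'$ therefore have $d_ry'$-measure at most $CK_1$. For each of them, \eqref{sep} provides a coordinate of $t$ in which $P_ty-P_ty'$ moves with speed at least $c\sigma$. Its displacement across $J$ in this coordinate is at least $Rw$.

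On $J$, the function $f^y(\cdot+P_ty)$ changes by $O((r/w)^{d+1}Rw/D)$, and likewise for $y'$. The vector $P_ty-P_ty'$ is affine in $t$ up to $O((Rw)^2/D)$. Since $A_2$ and $A$ are large, we may freeze the two functions, linearize $P_{t_0}$ on the piece at $y$, and make the relative motion affine. The inner product changes by $O(r^d/R)$. Lemma \ref{line}, applied along the chosen coordinate, now bounds the contribution of $(y,y',J)$ by $CK_1R^{-c}r^d|J|$.

Summing over $y'$, $y$, $J$ and the $O(j)$ dyadic values of $\sigma$ gives $CjK_1^2R^{-c}$. Choose $K_1=R^{c/3}$ and $K=K_1^{\gamma/8}$.
\end{proof}

\begin{lemma}\label{good}
Let $N\to\infty$ and $L=\lceil\log^2N\rceil$. There are decreasing events $G_j\in\F_{j-L}$, $AL\le j\le N$, and a number $j_1=o(N)$ such that, uniformly in $j$,
\begin{enumerate}
\item $\E1_{G_N^c}=o(1/N)$ and $\E1_{G_j}|V_j-Z'_{j-L}|=o(1)$;
\item $\E1_{G_j}(|\Delta_j|-N^{2/3})_+^2=o(1)$ for $j\ge j_1$.
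\end{enumerate}
Furthermore, $\E Z_j\log^+Z_j\le C\log^2j$ for all $j\ge2$.
\end{lemma}

\begin{proof}
For (1), intersect the events of Lemma \ref{famvar} up to time $j$.

For (2), Lemmas \ref{jumps} and \ref{decay} with $K=\infty$ give $\EE T_i(N^{0.6})\le N^{-c_0}$ for $L\le i\le N$. Fix $b>0$ with $3b<\min(c_0,0.05)$, and let $\ell=\lceil N^{1-b}\rceil$. For $i\ell\le j<(i+1)\ell$, use pieces of size $r=e^{-(i-2)\ell}$ and write $\Delta_j=\int\Delta_j^y\,d_ry$ accordingly. If $i\ge i_0$, a large constant, then \eqref{transfer} gives
\[
\int\E(|\Delta_j^y|-CN^{0.6})_+^2\,d_ry\le CN^{-c_0}.
\]
Let $\mathcal N_i$ be the $d_ry$-measure of the pieces involved whose images come within $2e^{-(i-1)\ell}$ of $X_{(i-1)\ell}$. No other piece contributes to $\Delta_j$, and $\E\mathcal N_i\le Cq(\ell)\le C/\ell$. Intersect $G_j$ with the events $\{\mathcal N_{i'}\le N^{3b}\}$ for $i_0\le i'\le i$. In total this removes measure $O(N^{-1-b})$. On the new $G_j$, the Cauchy--Schwarz inequality bounds the integral in (2) by $CN^{3b-c_0}$. We take $j_1=i_0\ell$.

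The last claim is a local entropy estimate in the spirit of \cite{HS}. Let $H_j=\E Z_j\log Z_j$. Let $j$ be large and $j\le j'\le(1+c)j$, and decompose $Z=\int Z^y\,d_ry$ with $r=e^{-j}$. The function $(x,x')\mapsto x'\log(x'/x)$ is convex and homogeneous, so
\[
H_{j'}-H_j\le\int\big(\E Z^y_{j'}\log Z^y_{j'}-\E Z^y_j\log Z^y_j\big)\,d_ry .
\]
Here $-\E Z_j^y\log Z_j^y\le Cr^d$. Also $x\log x\le x\log j+x^2/j$, and $\int\E(Z^y_{j'})^2d_ry\le Cj$ by \eqref{energy} and \eqref{transfer}. Thus $H_{j'}-H_j\le C\log j$, and iteration gives $H_j\le C\log^2j$. Finally, $Z_j$ vanishes outside a set of bounded measure.
\end{proof}

The following lemma is the analogue of Yaglom's exponential limit law.

\begin{lemma}\label{yaglom}
For $s>0$ and $0\le f\in C_c(I\times\R^d)$,
\[
\lim_{N\to\infty}N\int_I\int f\cdot\big(1-e^{-s(k^N*\nu_t)/N}\big)\,dx\,dt=\frac{2s}{2+s}\int_I\int f\,d\nu_t\,dt .
\]
\end{lemma}

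\begin{proof}
We first work with $\chi_0$ in place of $1_U$. Put
\[
s_j=\Big(\frac1s+\frac{N-j}{2N}\Big)^{-1},\qquad\phi_j(x)=N(1-e^{-s_jx/N}).
\]
Then $\phi_{j+1}(x)-\phi_j(x)=-\frac12x\phi_j''(x)+O(x/N^2)$. Let $j_0=(A+1)L$ and $f_0=f(t,X_{j_0})$. Since $0\le\phi_j\le N$, Lemma \ref{good}(1) gives
\begin{multline}\label{tele}
\E f_0\big(\phi_N(Z_N)-\phi_{j_0}(Z_{j_0})\big)\\
=\sum_{j_0\le j<N}\E f_01_{G_j}\big(\phi_{j+1}(Z_{j+1})-\phi_j(Z_j)\big)+o(1).
\end{multline}
It also gives $\E1_{G_j}\Delta_i^2\le C$ for $j-L\le i\le j$. By Taylor's formula, the last difference in \eqref{tele} equals
\[
\phi_j'(Z_j)\Delta_j+\tfrac12\phi_j''(Z_{j-L})\Delta_j^2-\tfrac12Z_{j+1}\phi_j''(Z_{j+1})+O(Z_{j+1}/N^2+e_j/N),
\]
where
\[
e_j=\Delta_j^2\min\Big(1,\frac1N\sum_{i=j-L}^j|\Delta_i|\Big)\le2(|\Delta_j|-N^{2/3})_+^2+\frac2{N^{1/3}}\sum_{i=j-L}^j(\Delta_j^2+\Delta_i^2).
\]
Thus $\E1_{G_j}e_j$ is bounded, and it is $o(1)$ for $j\ge j_1$. The term linear in $\Delta_j$ integrates to zero. The function $x\phi_j''(x)$ has second derivative $O(N^{-2})$, so by the martingale property we may replace $Z_{j+1}$ by $Z_{j-L}$ in the third term, with integrated error $O(L/N^2)$. Hence the right side of \eqref{tele} is
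\[
\frac12\sum_j\E f_01_{G_j}\phi_j''(Z_{j-L})(V_j-Z_{j-L})+o(1).
\]
By Lemma \ref{good}(1) and \eqref{rate}, its absolute value is at most
\[
Cs^2\|f\|_\infty\int\chi_0(1-\chi_0)\,dm+o(1),
\]
with $C$ independent of $\chi_0$.

Since $\log^2j_0=o(\log N)$, the entropy bound shows that $\E Z_{j_0}1_{Z_{j_0}>\sqrt N}\to0$. Therefore $\E f_0\phi_{j_0}(Z_{j_0})$ tends to $\frac{2s}{2+s}\iint f\,dP_t(\chi m)\,dt$. Since $\phi_N(x)\le sx$, we may replace $f_0$ by $f(t,X_N)$ in $\E f_0\phi_N(Z_N)$. This last quantity is monotone in $\chi_0$. Approximating $1_U$ from above and from below completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For (1), cover $E$ by balls of radius $\sqrt\eps$, linearize $P_t$ on each, and apply Lemma \ref{decay}.

In (2), we may assume that $f\ge0$ is Lipschitz and supported in $I\times\R^d$. Since $k^N*\nu_t$ vanishes outside $(P_tE)_{e^{-N}}$, letting $s\to\infty$ in Lemma \ref{yaglom} gives the lower bound.

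For the upper bound, define $\nu_t^+$ as $\nu_t$, with $U$ replaced by a small compact neighbourhood whose boundary is $m$-null. Let $\eta>0$, $\ell=\lfloor\eta N\rfloor$ and $Y_t=(P_tE)_{e^{-N-2\ell}}$. By \eqref{cover} and Lemma \ref{decay}, with $b=C/\eta$,
\[
\int_{Y_t}f\,dx\le\int f\,\min\big(1,b\,(k^N*\nu_t^+)/N\big)\,dx+o(1/N).
\]
We have $\min(1,bx)\le(1-e^{-sx})/(1-e^{-s/b})$. Applying Lemma \ref{yaglom} and letting $s\to\infty$, we get
\[
\limsup_{N\to\infty}\,(N+2\ell)\int_I\int_{Y_t}f\le2(1+2\eta)\int_I\int f\,d\nu_t^+\,dt .
\]
Let $\eta\to0$ and shrink the neighbourhood to $U$. Intermediate values of $\eps$ follow by monotonicity.
\end{proof}

\section{Dynamics of the frame flow}\label{dyn}

\subsection{Frames and limit sets}

In this subsection and the next, $\delta$ is arbitrary. For the background we refer to \cite{Su} and \cite{SW}. Let $G$ be the group of orientation preserving isometries of $\mathbb H^{d+1}=\R^d\times(0,\infty)$, with a left invariant metric. It acts on $\R^d\cup\{\infty\}$ by M\"obius maps, and $\Gamma\backslash G$ is the frame bundle of $M$. Let $n_z$ be translation by $z$, let $a_r$ be dilation by $r$, and let $G_0$ be the stabilizer of $0$. The frame flow is right multiplication by the $a_r$. The set $NW=\{g\in G\mid g(0),g(\infty)\in\Omega\}$ is compact modulo $\Gamma$.

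Let $\mu_g$ be the restriction of $\hm^\delta$ to $\R^d\cap g^{-1}\Omega$. It depends only on $\Gamma g$, and
\begin{equation}\label{conf}
\int f\,d\mu_g=\int(f\circ h)\,|h'|^\delta\,d\mu_{gh}\quad(h\in G),\qquad(\mu_g)_{z,r}=\mu_{gn_za_r}.
\end{equation}
By Sullivan's theorem \cite{Su}, $\mu_g$ is a Radon measure with support $\R^d\cap g^{-1}\Omega$. By compactness and \eqref{conf}, the measures $\mu_g$, $g\in NW$, are uniformly $\delta$-regular.

Let $\hat\bms$ be the probability measure on $\Gamma\backslash NW$ which lifts $\bms/\|\bms\|$ and is invariant under the right action of $SO(d)$. It is invariant under the frame flow. In the coordinates $gpn_z$, with $p\in G_0$ and $z\in\R^d$, it has the form $d\mu_{gp}(z)\,d\varsigma_g(p)$. Locally, $\varsigma_g$ is comparable to the product of $\hm^\delta|_\Omega$ in the variable $gp(\infty)$ with Haar measure on the linear similarities. In particular, for $g\in NW$ and small $\eps$, it gives mass at least $\eps^C$ to the $\eps$-ball about the identity.

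The dynamical input is the following theorem of Sarkar and Winter \cite[Theorem 1.1]{SW}. It is stated there for smooth functions, and the Lipschitz form follows by mollification.

\begin{theorem}\label{mix}
There are $C,\alpha_0>0$ such that, for bounded Lipschitz functions $\Phi_1,\Phi_2$ on $\Gamma\backslash G$ and $0<r\le1$,
\[
\Big|\int\Phi_1(xa_r)\Phi_2(x)\,d\hat\bms-\int\Phi_1\,d\hat\bms\int\Phi_2\,d\hat\bms\Big|\le Cr^{\alpha_0}\|\Phi_1\|_{\Lip}\|\Phi_2\|_{\Lip},
\]
where $\|\Phi\|_{\Lip}=\|\Phi\|_\infty+\Lip\Phi$.
\end{theorem}

\subsection{The scenery of a limit set}

Let $\PP_0$ be the law of $\mu_g$ when $g$ has law $\hat\bms$, and let $H_0=\R_+\times SO(d)$.

\begin{proposition}\label{limit}
Every $\mu_g$ with $g\in NW$ is equidistributed for $\PP_0$, and $(\PP_0,H_0)$ is a scenery of dimension $\delta$. Its mean measure is
\[
\bar\mu=\frac{\delta\Theta}{|S^{d-1}|}\,|z|^{\delta-d}\,dz .
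\]
\end{proposition}

\begin{proof}
By \eqref{conf} it suffices to prove \eqref{E} with $\varrho=1$, for a test function $f$ supported in $B(0,2)$. Assume that $\Lip F=1$ and that $F$ has mean zero. By \eqref{conf}, $\Phi(g)=F(\mu_g)$ is Lipschitz on $\Gamma\backslash NW$. Extend it to $\Gamma\backslash G$ with $\|\Phi\|_{\Lip}\le C$.

We use Margulis' thickening argument. Let $p\in G_0$ be $\eps$-close to the identity and let $|z|\le2$. Then $pn_z=n_{p(z)}p'$ with $p'\in G_0$, and both $p'$ and $a_r^{-1}p'a_r$ are $O(\eps)$-close to the identity. By \eqref{conf},
\[
\int f(z)\Phi(gn_za_r)\,d\mu_g(z)=\int f(z)\Phi(gpn_za_r)\,d\mu_{gp}(z)+O(\eps).
\]
Average this against $\phi(p)\,d\varsigma_g(p)$, where $\phi$ is a probability density supported in the $\eps$-ball with $\|\phi\|_{\Lip}\le\eps^{-C}$. The integral on the right becomes the correlation of $\Phi$ with the $\Gamma$-periodization of $gpn_z\mapsto\phi(p)f(z)$. By Theorem \ref{mix} it is $O(r^{\alpha_0}\eps^{-C})$. Taking $\eps$ to be a small power of $r$ proves \eqref{E}.

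For $h\in H_0$ we have $\mu_{gh^{-1}}=\|h\|^\delta h\mu_g$, so $\PP_0$ has the required invariance. For $d\ge2$ this invariance and $\bar\mu(B(0,1))=\Theta$ determine $\bar\mu$. For $d=1$ we must also check that $\bar\mu$ is even. Let $\phi$ be odd, Lipschitz and supported in $[-1,1]$. By antisymmetry,
\[
r^{-\delta}\iint f(z)\,\phi((z'-z)/r)\,d\mu_g(z')\,d\mu_g(z)=O(r).
\]
By \eqref{E}, the left side tends to $\int f\,d\mu_g\int\phi\,d\bar\mu$ as $r\to0$. Hence $\int\phi\,d\bar\mu=0$.
\end{proof}

\subsection{Proof of Theorem \ref{geod}}

Assume now that $\delta=d/2$. Let $\PP$ be the law of the product of two independent samples from $\PP_0$, and let $H=H_0\times H_0$.

\begin{proposition}\label{prod}
The pair $(\PP,H)$ is a scenery of dimension $d$ on $\R^{2d}$, and $\mu_g\times\mu_{g'}$ is equidistributed for all $g,g'\in NW$. Every map
\[
Q(a,b)=T(s_1O_1a+s_2O_2b),\qquad T\in GL(d,\R),\ s_i>0,\ O_i\in O(d),
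\]
is admissible, and
\[
\kappa(Q)=\frac{\kappa_0}{|\det T|\,(s_1s_2)^\delta},\qquad\text{where }\kappa_0=\frac{\delta^2\Theta^2}{|S^{d-1}|}.
\]
\end{proposition}

\begin{proof}
If $F$ is Lipschitz, then $F(\mu\times\mu')$ is Lipschitz in each factor. So \eqref{E} follows by applying Proposition \ref{limit} in one variable and then in the other. For $(a,b)\ne0$, the space $\mathfrak h(a,b)$ contains one of the two factors $\R^d$, which gives \eqref{sub}. Finally, the mean measure is $\bar\mu\times\bar\mu$, and $|b|=s_1|a|/s_2$ on $\ker Q$. Hence
\[
\kappa(Q)=\Big(\frac{\delta\Theta}{|S^{d-1}|}\Big)^2\frac1{|\det T|(s_1s_2)^\delta}\int\big(\vartheta(y/e)-\vartheta(y)\big)\frac{da}{|a|^d},
\]
where $y=(a,b)\in\ker Q$. In polar coordinates the last integral is $|S^{d-1}|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geod}]
We may assume that $f\ge0$ is supported in a small ball, and lift it to $\mathbb H^{d+1}$. The lift of $C(M)$ is the union of all geodesics with both endpoints in $\Omega$. Choose a half-space model with $\infty\in\Omega$, and parametrize oriented geodesics by their endpoints $z=(\xi,\eta)\in\R^{2d}$. The measure $m=\hm^\delta|_\Omega\times\hm^\delta|_\Omega$ is equidistributed by Proposition \ref{prod}.

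For the points of $\mathbb H^{d+1}$ we use Cartesian coordinates $(x,t)\in\R^d\times\R$ in the Klein model. A geodesic along which $t$ increases is a segment of a line $x=P_t(z)=u+tv$. The map $z\mapsto(u,v)$ is a diffeomorphism between open sets, so \eqref{sep} holds.

Consider an interior point of such a geodesic. A variation $(a,b)$ of the endpoints produces there the normal displacement $s_1O_1a+s_2O_2b$, where the $O_i$ are isometries and $s_1s_2=|\xi-\eta|^{-2}$. Indeed, both factors equal $|\xi-\eta|^{-1}$ at the top of the semicircle in the half-space model, and they vary like $e^s$ and $e^{-s}$ along it. Thus $DP_t$ has the form in Proposition \ref{prod}, where $T$ projects the normal space to the slice $\{t=\mathrm{const}\}$ along the geodesic. If $d\vol=\mathcal J\,dx\,dt$, then $ds=\mathcal J|\det T|\,dt$. Consequently,
\begin{equation}\label{jac}
\frac{\mathcal J}{\kappa(DP_t)}\,dm\,dt=\frac1{\kappa_0}\,d\bms .
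\end{equation}

Call a compact set $U$ of oriented geodesics \emph{tame} if it lies in the domain of such a parametrization, for some choice of $\infty$ and of the $t$-axis, and has $m$-null boundary. Let $C_U$ be the union of its geodesics with endpoints in $\Omega$. We claim that
\begin{equation}\label{tame}
\log(1/\eps)\int_{(C_U)_\eps}f\,d\vol\longrightarrow\frac2{\kappa_0}\int_Uf\circ\Pi\,d\bms ,
\end{equation}
where the last integral is over vectors tangent to geodesics in $U$. By a partition of unity we may restrict $t$ to a short interval. We may then keep only the geodesics that stay close to $\spt f$ during this interval, and for these the family $P_t$ is admissible. The slopes $v$ are bounded. So, on $\spt f$, the slice of $(C_U)_\eps$ lies between $(P_tE)_{c\eps}$ and $(P_tE)_{C\eps}$, where $E=U\cap\spt m$. Theorem \ref{main}, applied to $f\mathcal J$, and \eqref{jac} now give \eqref{tame}.

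For a generic $t$-axis, the geodesics contained in slices form a null set, and so do those ending at $\infty$. Hence the oriented geodesics meeting a neighbourhood of $\spt f$ are covered by one tame set, its reversal, and finitely many tame sets of arbitrarily small total measure. Reversal preserves $\bms$ and does not change $C_U$. Thus \eqref{tame} gives the limit $\kappa_0^{-1}\int f\circ\Pi\,d\bms$, as required.
\end{proof}

The same argument settles Buffon's needle problem for limit sets. Below, $P_V$ is the orthogonal projection onto $V$, and $dV$ is the invariant probability measure on the Grassmannian $G(n,d)$.

\begin{corollary}\label{buffon}
Let $\Omega\subset\R^n$ be the limit set of a Zariski dense convex cocompact hyperbolic $(n+1)$-manifold, and suppose that its dimension is an integer $d<n$. Then $\hm^d(P_V(\Omega_\eps))=O(1/\log(1/\eps))$ uniformly in $V\in G(n,d)$, and
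\[
\lim_{\eps\to0}\ \log(1/\eps)\int_{G(n,d)}\mathcal L^d(P_V(\Omega_\eps))\,dV=\frac{2\,|S^{n-1}|\,\hm^d(\Omega)}{d\,|S^{n-d-1}|\,\Theta}.
\]
\end{corollary}

\begin{proof}
Use Proposition \ref{limit} with $n$ in place of $d$. Every surjective linear map satisfies \eqref{sub}, and for $g\in NW$,
\[
\kappa\big(P_V\,g'(z)\big)=|g'(z)|^{-d}\,d\,\Theta\,|S^{n-d-1}|/|S^{n-1}| .
\]
In local orthonormal frames for $V$, the maps $P_V\circ g$ form an admissible family. Apply Theorem \ref{main} to $\mu_g$ and use \eqref{conf}. This treats $\Omega$ outside an arbitrarily small neighbourhood of $g(\infty)$. The remaining part is bounded in the same way with a second frame.
\end{proof}

\end{document}
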